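\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\FF{{\mathbb F}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\Lf{{\mathfrak L}}
\newcommand\eps{\varepsilon}
\newcommand\ad{\operatorname{ad}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\gr{\operatorname{gr}}

\begin{document}

\title[Minimal Ramification Depth]{The Minimal Ramification Depth\\
of an Infinite Extension of a Local Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the least possible depth of ramification of an infinite totally
ramified Galois pro-$p$ extension of $\FF_q((1/t))$, where $q=p^n$ with $n\ge2$
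and $p\ge7$. It is $(\sqrt q+1)/(\sqrt q-1)$ when $n$ is even and
$1+(p^{h+1}+3+p^{-h}+q^{-1})/(q-1)$ when $n=2h+1$. The same values hold for
ramified $p$-adic fields, and they decide when the $p$-tower of bounded depth
over the affine line, split at the origin, is infinite. They are explained by
the affine root systems $A_1^{(1)}$ and $A_2^{(2)}$.
\end{abstract}

\maketitle

\section{Introduction}

A tower of global fields that is tamely ramified at finitely many places has
bounded root discriminant. With wild ramification this remains true if one
bounds the \emph{depth}, that is, the largest ramification break in the upper
numbering. Hajir and Maire (\cite{HM}) introduced the Galois groups of the
maximal $p$-extensions of bounded depth, and the first question about these
groups is for which depths they are infinite. The Golod--Shafarevich inequality
gives sufficient conditions. Discriminant bounds, or for function fields the
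bound of Drinfeld and Vl\u adu\c t (\cite{DV}), give necessary ones. In general
the two are far apart.

The question is already present over a single local field $K$: how small can the
depth of an infinite totally ramified Galois pro-$p$ extension of $K$ be? The
familiar extensions give no hint, since those with a $p$-adic Lie group as
Galois group have infinite depth, by theorems of Sen and Wintenberger
(\cite{Sen,W1}). Abrashkin (\cite{Ab}) has described the ramification groups
explicitly for extensions of exponent $p$ and nilpotency class less than $p$,
but totally ramified extensions of this kind are finite if their depth is.

We answer the question when the residue field has $q=p^n$ elements, with $n\ge2$
and $p\ge7$, and $K$ is of characteristic $p$ or ramified over $\QQ_p$. Our main
result (Theorem \ref{local}) is that there is a least depth and that it equals
$1+\eps_q$, where
\begin{equation}\label{epsilon}
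\eps_q=
\begin{cases}
\dfrac{2}{p^h-1}&\text{if $n=2h$,}\\[3mm]
\dfrac{p^{h+1}+3+p^{-h}+q^{-1}}{q-1}&\text{if $n=2h+1$.}
\end{cases}
\end{equation}
This also settles the finiteness question in the simplest global case. The
maximal $p$-extension of $\FF_q(t)$ that is split at $0$, unramified outside
$\infty$ and of depth at most $u$ there, is infinite precisely when
$u\ge1+\eps_q$ (Theorem \ref{global}). For even $n$ we prove this for all $p$.
In that case the Drinfeld--Vl\u adu\c t bound gives the correct necessary
condition, whereas for odd $n$ it does not.

To obtain these results we write an extension as an equation $F(g)=gA(t)$
between a unipotent element $g$ and its Frobenius transform, and read off the
depth from the Taylor series of a solution. A bound $1+\eps<2$ on the depth then
forces relations in the graded Lie algebra of the Galois group. There is one
family of relations for each finite base $p$ fraction greater than $\eps$, the
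digits being the exponents in an iterated bracket. Those of degree less than $p$
are leading terms of the relations of \cite{Ab}, but we need them in all degrees.
We then ask for the smallest sequence of digits that an infinite-dimensional Lie
algebra can support. Leaving out zeros, it is $2,2,2,\dots$ for even $n$ and
$1,3,2,4,2,4,\dots$ for odd $n$. These are the lengths of successive root
strings in $A_1^{(1)}$ and $A_2^{(2)}$, and they are the digits of $\eps_q$.

The extensions that attain the bound are obtained by pulling back the Lang map
of a loop group to a line. This way of making coverings of the affine line goes
back to Nori (\cite{No}). As a by-product they give, for odd $n\ge3$ and
$p\ge5$, a lower bound for Ihara's constant that exceeds those of Zink
(\cite{Zi}) and of Bassa, Beelen, Garcia and Stichtenoth (\cite{BBGS}).

We do not determine the least depth for $n=1$, or for odd $n$ and $p\le5$. In
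the local problem we also leave open the primes $2$ and $3$ for even $n$, and
the unramified extensions of $\QQ_p$.

\medskip\noindent\emph{Conventions.}
Throughout, $q=p^n$ with $n\ge2$, $h=\lfloor n/2\rfloor$, and $k$ is an
algebraic closure of $\FF_q$. Ramification groups are numbered as in \cite{Se}.
A Galois extension of complete discretely valued fields with group $G$ has
\emph{depth at most $u$}, where $u\ge0$, if $G^v=1$ for all $v>u$. We write
$E(T)=\sum_{i<p}T^i/i!$ for the truncated exponential.

\tableofcontents

\section{Lie Algebras}

This section contains the algebra behind the lower bound and makes no reference
to ramification. All Lie algebras in it are over $k$, graded, and generated by
finitely many elements of degree $1$.

\subsection{Two generators}

We need two finiteness criteria. The calculations are of a kind familiar from
the theory of thin Lie algebras, where the same two loop algebras appear (cf.\
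\cite{CMNS}).

\begin{lemma}\label{centre}
An infinite-dimensional Lie algebra $M$ has an infinite-dimensional graded
quotient with trivial centre.
\end{lemma}
\begin{proof}
A graded ideal has finite codimension if and only if it contains one of the
finite-dimensional spaces $M_d$ with $d\ge1$. By Zorn's lemma there is therefore
a maximal graded ideal of infinite codimension. A non-zero homogeneous central
element of the quotient would span an ideal and contradict maximality.
\end{proof}

In the next two lemmas $M$ is generated by elements $x$ and $y$ of degree $1$,
and we put $X=\ad x$ and $Y=\ad y$.

\begin{lemma}\label{A11}
Let $p\ge5$. If $X^3y=Y^3x=0$ and $(X^2Y^2)^mx=0$ for some $m$, then $M$ is
finite-dimensional.
\end{lemma}
\begin{proof}
By Lemma \ref{centre} we may assume that the centre is trivial. The first two
relations give the operator identities
\begin{align}
X^3Y-3X^2YX+3XYX^2-YX^3&=0,\label{P1}\\
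Y^3X-3Y^2XY+3YXY^2-XY^3&=0.\label{P2}
\end{align}
For $v\in M$ put $v'=XYv$, and call $v$ \emph{good} if
\[
Xv=0,\qquad Xv'=0,\qquad Y^3v=0,\qquad XY^2v=Yv'.
\]
The element $x$ is good, the last condition being $[[x,y],[y,x]]=0$.

We claim that if $v$ is good then so is $v'$. Applying (\ref{P1}) and (\ref{P2})
to $Yv$ gives $-2X^2Yv'=0$ and $-2Y^3v'=0$. It remains to see that
$d=XY^2v'-YXYv'$ vanishes. Applying (\ref{P1}) to $Y^2v$ gives $-3Xd=0$, and
applying (\ref{P2}) to $v'$ gives $3Yd=0$. Thus $d$ is central and hence zero.

Put $v_0=x$ and $v_{i+1}=v_i'$. The span of $y$ and all the $v_i$, $Yv_i$,
$Y^2v_i$ is stable under $X$ and $Y$, so it is $M$. As $X^2Y^2v_i=v_{i+2}$, we
have $v_i=0$ for $i\ge2m$.
\end{proof}

\begin{lemma}\label{A22}
Let $p\ge7$. If $Y^2x=X^5y=0$ and $(Y^2X^4)^my=0$ for some $m$, then $M$ is
finite-dimensional.
\end{lemma}
\begin{proof}
Again we may assume that the centre is trivial. This time the identities are
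\begin{gather}
Y^2X-2YXY+XY^2=0,\label{R1}\\
X^5Y-5X^4YX+10X^3YX^2-10X^2YX^3+5XYX^4-YX^5=0.\label{R2}
\end{gather}
Call $w\in M$ \emph{good} if
\[
Yw=YXw=YX^2w=X^5w=0.
\]
The element $y$ is good, because $YXy=-Y^2x$ and $YX^2y=XYXy$. For a good $w$ we
put
\[
b=YX^3w,\qquad w'=YXb.
\]
Applying (\ref{R1}) to $X^2w$ gives $Yb=0$. The element $YX^4w-2Xb$ is killed by
$Y$, by (\ref{R1}) applied to $X^3w$, and by $X$, by (\ref{R2}) applied to $w$.
Hence
\begin{equation}\label{diamond}
YX^4w=2Xb.
\end{equation}
Now (\ref{R2}) applied to $Xw$ reads $10X^3b-20X^3b=0$, and (\ref{R1}) applied
to $X^4w$ reads $-4YX^2b+2Xw'=0$. Therefore
\[
X^3b=0,\qquad YX^2b=\tfrac12Xw'.
\]
Applying (\ref{R1}) to $b$, $Xb$ and $X^2b$, and then (\ref{R2}) to $Xb$, we get
in turn
\[
Yw'=0,\qquad-\tfrac32YXw'=0,\qquad-YX^2w'=0,\qquad-\tfrac32X^5w'=0.
\]
So $w'$ is good.

Put $w_0=y$, $w_{i+1}=w_i'$ and $b_i=YX^3w_i$. The formulas above show that the
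span of $x$, the $X^rw_i$ with $r\le4$ and the $X^rb_i$ with $r\le2$ is stable
under $X$ and $Y$, so it is $M$. By (\ref{diamond}) we have
$Y^2X^4w_i=2w_{i+1}$, and thus $w_i=0$ for $i\ge m$.
\end{proof}

\subsection{Digit relations}

We now define the Lie algebras that will dominate those of our Galois groups.

\begin{definition}
For a real number $\eps\ge0$ let $\Lf(\eps)$ be the Lie algebra with generators
$D_j$, $j\in\ZZ/n$, and relations
\begin{equation}\label{digit}
(\ad D_{j-m})^{r_m}\cdots(\ad D_{j-2})^{r_2}(\ad D_{j-1})^{r_1}D_j=0
\end{equation}
for all $j$ and all sequences of digits $0\le r_1,\dots,r_m<p$ whose
\emph{value} $\sum_ir_ip^{-i}$ is greater than $\eps$.
\end{definition}

Summing geometric series we find that (\ref{epsilon}) can be written as
\begin{equation}\label{expansion}
\eps_q=
\begin{cases}
\sum_{i\ge1}2p^{-ih}&\text{if $n$ is even,}\\[1mm]
p^{-h}+3p^{-n}+\sum_{i\ge1}\bigl(2p^{-h-in}+4p^{-(i+1)n}\bigr)&\text{if $n$ is odd.}
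\end{cases}
\end{equation}
For $p\ge5$ this is the expansion of $\eps_q$ in base $p$.

\begin{proposition}\label{finite Lie}
Assume that $p\ge5$ if $n$ is even and that $p\ge7$ if $n$ is odd. If
$\eps<\eps_q$, then $\Lf(\eps)$ is finite-dimensional.
\end{proposition}
\begin{proof}
We refer to the relations by their values. For $0<i<h$ we have $p^{-i}>\eps_q$.
Hence two generators commute unless their indices differ by $\pm h$. Put $x=D_j$
and $y=D_{j-h}$.

Let $n$ be even. The value $3p^{-h}$ exceeds $\eps_q$ and gives $Y^3x=X^3y=0$. A
sufficiently long partial sum of (\ref{expansion}) exceeds $\eps$ and gives
$(X^2Y^2)^mx=0$. By Lemma \ref{A11}, $\Lf(\eps)$ is the sum of $h$ commuting
finite-dimensional subalgebras.

Let $n$ be odd. The values $2p^{-h}$ and $p^{-h}+4p^{-n}$ exceed $\eps_q$ and
give $Y^2x=0$ and $X^5y=-X^4Yx=0$. For large $m$ the partial sum of
(\ref{expansion}) that ends with $2p^{-h-mn}$ exceeds $\eps$, and it gives
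$(Y^2X^4)^my=0$. We renumber the generators by $e_i=D_{-ih}$, which is possible
as $h$ is prime to $n$. By Lemma \ref{A22} the subalgebra $M_i$ generated by
$e_i$ and $e_{i+1}$ is finite-dimensional. It suffices to show that $\sum_iM_i$
is stable under all the $\ad e_a$.

We first check that
\begin{equation}\label{triple}
[e_a,[e_b,e_c]]=0\qquad\text{for distinct $a,b,c\in\ZZ/n$.}
\end{equation}
Generators that are not neighbours commute, so we may take $\{b,c\}=\{i,i+1\}$
and $a=i-1$ or $a=i+2$. The first case is the relation of value
$p^{-h}+p^{-h-1}>\eps_q$. If $n=3$ the two cases coincide. If $n\ge5$, then
$e_i$ and $e_{i+2}$ commute, so that
$[e_{i+2},[e_i,e_{i+1}]]=[e_i,[e_{i+2},e_{i+1}]]$, and we are in the first case
again.

Now let $x=e_i$, $y=e_{i+1}$, $c=[x,y]$, and let $z$ be any other generator. The
element $z'=[x,z]$ commutes with $y$ by (\ref{triple}). It also commutes with
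$x$, since either $z'=0$ or $z=e_{i-1}$, and $(\ad e_i)^2e_{i-1}=0$. Next, $c$
commutes with $y$ and $z$, and hence with all the $z_r=Y^rz$. From $[x,z_1]=0$
and
\[
[x,z_{r+1}]=[c,z_r]+[y,[x,z_r]]
\]
we get $[x,z_r]=0$ for $r\ge1$. So the span of $z'$ and the $z_r$, $r\ge0$, is
stable under $X$ and $Y$ and commutes with $c$. Its centralizer is then stable
under $X$ and $Y$ and contains $c$, and therefore contains $[M_i,M_i]$. Thus
$[z,M_i]$ is spanned by $[z,x]$ and $[z,y]$, which lie in $M_{i-1}+M_{i+1}$.
\end{proof}

\section{Lang Coverings}

Our aim here is to express the depth of a covering of the affine line by the
degrees of a sequence of polynomials.

Let $\ell$ be a power of $p$ and $J$ a finite-dimensional nilpotent associative
algebra over $\FF_\ell$. We let $U$ be the unipotent group with
$U(R)=1+J\otimes R$ for commutative $\FF_\ell$-algebras $R$, and we write $F$
for the map induced by the $\ell$-th power on $R$. The Lang map
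$g\mapsto g^{-1}F(g)$ is an \'etale torsor under the $p$-group $U(\FF_\ell)$.
Hence for $A\in U(k[t])$ the equation
\[
F(g)=gA
\]
defines a $U(\FF_\ell)$-torsor $Z_A$ over the affine line. Over $k((1/t))$ it is
a union of copies of the spectrum of one Galois extension, whose depth we call
the \emph{depth of $Z_A$}.

Assume that $A(0)=1$. We put
\[
\Pi=A\,F(A)\,F^2(A)\cdots\in U(k[[t]]),\qquad
H=\Pi(t+s)\,\Pi(t)^{-1}=\sum_{N\ge0}H_N(t)\,s^N.
\]
From $\Pi=AF(\Pi)$ we get
\begin{equation}\label{H equation}
H=A(t+s)\,F(H)\,A(t)^{-1},\qquad H_0=1.
\end{equation}
These conditions determine the $H_N$ recursively, over any $k[t]$-algebra, and
show that they are polynomials in $t$. We shall combine them with the
description of ramification by the splitting of a covering over discs, which is
the one used by Abbes and Saito (\cite{AS}).

\begin{proposition}\label{Taylor}
Let $\eps\ge0$. Then $Z_A$ has depth at most $1+\eps$ if and only if
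$\limsup_N(\deg H_N)/N\le\eps$.
\end{proposition}
\begin{proof}
Let $C$ be the completion of an algebraic closure of $k((1/t))$, with valuation
normalized by $v(1/t)=1$. For rational $\delta>0$ let $\Delta_\delta$ be the
closed disc of points $t+s$ with $v(s)\ge\delta$ in the rigid affine line over
$C$. Let $u$ be the depth of $Z_A$. We claim that $Z_A$ has a section over
$\Delta_\delta$ if and only if $1+\delta>u$.

Let $k((\pi))\subset C$ be the local extension at infinity and $G$ its group,
which we may assume to be non-trivial, and write $1/t=f(\pi)$. Over the
punctured residue disc at infinity, $Z_A$ is a union of copies of the map $f$ of
the punctured open unit disc to itself. By Weierstrass preparation the preimage
of $\Delta_\delta$ in one copy is given by
\[
v\bigl(f(T)-f(\pi)\bigr)=\sum_{\gamma\in G}v(T-\gamma\pi)\ge2+\delta.
\]
It is a union of closed discs of equal radius around the points $\gamma\pi$, and
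there is a section precisely when these discs are disjoint. If $\mu$ is the
largest of the $v(\gamma\pi-\pi)$ with $\gamma\ne1$, this happens precisely when
\[
2+\delta>\sum_{\gamma\in G}\min\bigl(\mu,v(\gamma\pi-\pi)\bigr).
\]
The right hand side is $u+1$ by \cite[Ch.\ IV, \S3, Lemma 3]{Se}, which proves
the claim.

If $g(s)$ is a section over $\Delta_\delta$, then $g(s)^{-1}g(0)$ satisfies
(\ref{H equation}), so it equals $H$, and $H$ converges on $\Delta_\delta$.
Conversely, if $H$ converges there and $g_0$ is a $C$-point above $t$, then
$g_0H^{-1}$ is a section. Thus $1+\delta>u$ if and only if $\deg H_N-\delta N$
tends to $-\infty$. We conclude by letting $\delta$ run through the rational
numbers greater than $\eps$.
\end{proof}

\section{Relations in the Galois Group}

In this section $L$ is a finite totally ramified Galois extension of
$K=\FF_q((1/t))$ whose group $G$ is a $p$-group, and we show that a small depth
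forces the relations (\ref{digit}). We take $\ell=p$ and let $J$ be the
augmentation ideal of $\FF_p[G]$. We put $I=J\otimes k$ and
$\gr k[G]=\bigoplus_{d\ge0}I^d/I^{d+1}$.

\subsection{A normal form}

The inclusion $G\subset U(\FF_p)$ turns $L$ into a $U(\FF_p)$-torsor over $K$.
As $U$ is a successive extension of vector groups we have $H^1(K,U)=1$, so this
torsor is given by $F(g)=gA$ for some $A\in U(K)$. We extend scalars to
$k((1/t))$, which changes neither the group nor the depth. We may then replace
$A$ by $bAF(b)^{-1}$ for any $b\in U(k((1/t)))$.

Let $V$ be the $k$-span of the $t^a$ with $a>0$ and $p\nmid a$. We have
\[
k((1/t))=V\oplus(1-F)\,k((1/t)),
\]
so by working modulo successive powers of $J$ we can arrange that
$A\in1+J\otimes V$. The projection onto $V$ takes $K$ to polynomials over
$\FF_q$. Hence the new $A$ still has coefficients in $\FF_q$ modulo $J^2$. We
write
\begin{equation}\label{normal form}
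A=E(tD)+\sum_{a\ge2,\ p\nmid a}B_at^a,\qquad D,B_a\in I,
\end{equation}
and let $D_j$ be the class of $F^j(D)$ in $I/I^2$. By what we just said, $D_j$
depends only on $j$ modulo $n$.

\subsection{Symbols}

The exponents in the product $\Pi$ are added with carries, and we need a
filtration in which the carries become negligible. For an integer
$a=\sum_ia_ip^i\ge0$ with digits $a_i$ put $|a|=\sum_ia_i$. For $d\ge0$ let
$R_d$ be the set of series $\sum_ac_at^a$ over $k[G]$ with $c_a\in I^{|a|+d}$.
The \emph{symbol} of such an element of $R_d$ is
\[
\sum_a\bar c_a\,t_0^{a_0}t_1^{a_1}\cdots,\qquad
\bar c_a\in I^{|a|+d}/I^{|a|+d+1},
\]
a formal series over $\gr k[G]$ in central variables $t_i$ subject to $t_i^p=0$.

We have $|a+b|\le|a|+|b|$, with equality precisely when there is no carry. Hence
$R_dR_e\subset R_{d+e}$, and the symbol of a product is the product of the
symbols. The coefficient of $s^{p^j}$ in $(t+s)^a$ is $a_jt^{a-p^j}$. So the
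operation that takes $f(t)$ to the coefficient of $s^{p^j}$ in $f(t+s)$ maps
$R_0$ to $R_1$, and acts on symbols as $\partial/\partial t_j$.

\begin{lemma}\label{symbol}
Let $A$ be any element of the form (\ref{normal form}) with $B_a\in I^{|a|+1}$
for all $a$. Then $H_{p^j}$ lies in $R_1$ and has symbol
\[
E(t_0\ad D_0)\,E(t_1\ad D_1)\cdots E(t_{j-1}\ad D_{j-1})
\bigl(D_j+t_j^{p-1}D_j^p\bigr).
\]
\end{lemma}
\begin{proof}
The series $\Pi$ and its inverse lie in $R_0$, and the symbol of $\Pi$ is
$\bar\Pi=E(t_0D_0)E(t_1D_1)\cdots$. Thus $H_{p^j}$ lies in $R_1$ and has symbol
$(\partial\bar\Pi/\partial t_j)\bar\Pi^{-1}$. As $t_i^p=0$, conjugation by
$E(t_iD_i)$ is the operator $E(t_i\ad D_i)$, and
\[
\frac{\partial E(t_jD_j)}{\partial t_j}\,E(t_jD_j)^{-1}=D_j+t_j^{p-1}D_j^p.
\qedhere
\]
\end{proof}

\begin{proposition}\label{relations}
Assume that $L/K$ has depth at most $1+\eps$, where $0\le\eps<1$. Then the $D_j$
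span $I/I^2$ and satisfy the defining relations of $\Lf(\eps)$ in $\gr k[G]$.
\end{proposition}
\begin{proof}
We begin by showing that $B_a\in I^{|a|+1}$ for all $a$. If not, we choose $a$
and $m$ with $B_a\in I^m\setminus I^{m+1}$ and $m\le|a|$, and with $m$ as small
as possible. Write $A=A^0+B$, where $B$ is the sum of those terms $B_bt^b$ of
(\ref{normal form}) for which $B_b\in I^m$. By the minimality of $m$, Lemma
\ref{symbol} applies to $A^0$. Let $H^0$ be the series attached to $A^0$. Modulo
$I^{m+1}$ the element $B$ is killed by $I$ on both sides, so that
\[
H\equiv H^0+\sum_{i\ge0}\bigl((F^iB)(t+s)-(F^iB)(t)\bigr)\pmod{I^{m+1}}.
\]
Consider the coefficient of $s^{p^j}t^{(a-1)p^j}$. The exponents occurring in
$B$ are prime to $p$, so the sum contributes $aF^j(B_a)$, which is not in
$I^{m+1}$. The monomial in the $t_i$ that belongs to $(a-1)p^j$ is not constant,
involves only the $t_i$ with $i\ge j$, and has degree at most $p-2$ in $t_j$. It
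therefore does not occur in the symbol of Lemma \ref{symbol}, and the
contribution of $H^0$ lies in $I^{|a-1|+2}=I^{|a|+1}\subset I^{m+1}$. It follows
that $\deg H_{p^j}\ge p^j$ for all $j$, contrary to Proposition \ref{Taylor}.

In particular $A\equiv1+tD$ modulo $I^2$. The span of the $D_j$ is stable under
$F$ and hence defined over $\FF_p$. If it were a proper subspace, a non-zero
linear form on $J/J^2=G/G^p[G,G]$ would vanish on $D_0$. The corresponding
subextension of degree $p$ would then split over $k((1/t))$, which is impossible
as $L/K$ is totally ramified.

Finally, Lemma \ref{symbol} now applies to $A$ itself. Let $r_1,\dots,r_m$ be
digits of value $\gamma>\eps$. By Proposition \ref{Taylor} the coefficient of
$t^{\gamma p^j}$ in $H_{p^j}$ vanishes for all large $j$. The corresponding
coefficient of the symbol is the left hand side of (\ref{digit}) divided by
$r_1!\cdots r_m!$. So (\ref{digit}) holds for large $j$, and by periodicity for
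all $j$.
\end{proof}

\section{Two Infinite Towers}

We turn to the construction of extensions of depth $1+\eps_q$. They will come
from the affine line. By a \emph{split $p$-extension} we mean a Galois pro-$p$
extension of $\FF_q(t)$ that is unramified outside $\infty$ and in which $t=0$
splits completely. Its depth is the depth at $\infty$.

\begin{lemma}\label{totally ramified}
A split $p$-extension is totally ramified at $\infty$.
\end{lemma}
\begin{proof}
Otherwise an inertia group lies in an open normal subgroup of index $p$. This
gives an unramified, hence constant, extension of $\FF_q(t)$ of degree $p$, in
which $t=0$ cannot split.
\end{proof}

\begin{proposition}\label{tower}
If $n$ is even, or if $p\ge5$, there is an infinite split $p$-extension of depth
at most $1+\eps_q$.
\end{proposition}
\begin{proof}
We use matrices over $\FF_q[z]$, of size $2$ if $n$ is even and of size $3$ if
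$n$ is odd. In terms of the matrix units $e_{ab}$ we put
\[
(x,y)=(e_{12},\,ze_{21})\qquad\text{and}\qquad(x,y)=(e_{12}+e_{23},\,ze_{31})
\]
respectively. As $x^p=y^p=0$, both $E(\tau x)$ and $E(\tau y)$ are one-parameter
groups. Let $J_m$ be the algebra of matrices over $\FF_q[z]/(z^m)$ that are
strictly upper triangular modulo $z$. We take $\ell=q$ and
\[
A=E(ty)\,E(t^{p^h}x).
\]
As $m$ varies we get a compatible system of torsors over the affine line over
$\FF_q$. Their fibres over $0$ consist of rational points, since $A(0)=1$. The
components through the point $(t,g)=(0,1)$ therefore define a split
$p$-extension.

A point $g$ above $t=1$ satisfies $F^i(g)=gA(1)^i$. Its degree over $\FF_q$ is
thus the order of $A(1)$ modulo $z^m$, a power of $p$. The trace of $A(1)$ is
$2+z$ in the even case and $3+z/2$ in the odd case. So $A(1)$ is not unipotent,
these orders are unbounded, and the extension is infinite.

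It remains to estimate the depth. We have $\Pi=\prod_{j\ge0}E(t^{p^j}x_j)$,
where $x_j=y$ if $j\equiv0$ and $x_j=x$ if $j\equiv h\pmod n$, and $x_j=0$
otherwise. The one-parameter property gives
\[
H=E(sC_0)\,E(s^pC_1)\,E(s^{p^2}C_2)\cdots,\qquad
C_j=\Ad\bigl(E(tx_0)\cdots E(t^{p^{j-1}}x_{j-1})\bigr)x_j.
\]
Hence $H_N=\prod_jC_j^{N_j}/N_j!$, where the $N_j$ are the digits of $N$. By
Proposition \ref{Taylor} it is enough to prove that $\deg_tC_j\le\eps_qp^j$.

Give $z^ie_{ab}$ the height $b-a$. The coefficient of $\tau^r$ in
$\Ad E(\tau x)$ raises the height by $r$. In $\Ad E(\tau y)$ it lowers the
height by $r$ if $n$ is even and by $2r$ if $n$ is odd. We expand $C_j$, applying
the factors in the order $j-1,j-2,\dots,0$, and bound the exponent $r$ that each
factor can contribute to a non-zero term.

If $n$ is even the heights lie in $[-1,1]$, so always $r\le2$. This gives
$p^{-j}\deg C_j\le\sum_{i\ge1}2p^{-ih}=\eps_q$.

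If $n$ is odd the heights lie in $[-2,2]$, so $r\le4$ for a factor with $x$ and
$r\le2$ for a factor with $y$. When $x_j=y$ the non-trivial factors have indices
$j-h-1,\ j-n,\ j-n-h-1,\dots$ and alternate between $x$ and $y$, whence
\[
p^{-j}\deg C_j\le\frac{4p^h+2}{q-1}<\eps_q.
\]
When $x_j=x$ they have indices $j-h,\ j-n,\ j-n-h,\dots$ and alternate between
$y$ and $x$. We now start at height $1$. So the first factor has $r\le1$ and
leaves us at height at least $-1$, and the second has $r\le3$. The resulting
bound for $p^{-j}\deg C_j$ is the series (\ref{expansion}).
\end{proof}

\section{The Minimal Depth}

\subsection{Local fields}

We can now put the two bounds together.

\begin{theorem}\label{local}
Let $K$ be a local field with residue field $\FF_q$, $q=p^n$, $n\ge2$, which is
of characteristic $p$ or ramified over $\QQ_p$. Assume that $p\ge5$ if $n$ is
even and that $p\ge7$ if $n$ is odd. Then $K$ has an infinite totally ramified
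Galois pro-$p$ extension of depth at most $u$ if and only if $u\ge1+\eps_q$.
\end{theorem}
\begin{proof}
Let first $K=\FF_q((1/t))$. Existence follows from Proposition \ref{tower} and
Lemma \ref{totally ramified}. Conversely, let $G$ be the group of a totally
ramified Galois pro-$p$ extension of depth at most $1+\eps$, where
$0\le\eps<\eps_q$. We must show that $G$ is finite. Note that $\eps_q<1$. By
Proposition \ref{finite Lie} we can choose an integer $i\ge1$ prime to $p$ such
that $\Lf(\eps)$ vanishes in degree $i$.

Let $Q$ be a finite quotient of $G$, with Zassenhaus filtration $Q_{(d)}$. By the
theorems of Jennings and Quillen (\cite{Qu}, \cite[Ch.\ 12]{DDMS}),
$\bigoplus_dQ_{(d)}/Q_{(d+1)}$ is the restricted Lie subalgebra of
$\gr\FF_p[Q]$ generated by the elements of degree $1$. In degrees prime to $p$
it coincides with the ordinary Lie subalgebra that they generate. Proposition
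\ref{relations} therefore shows that $Q$ is generated by $n$ elements and that
$Q_{(i)}=Q_{(i+1)}$. As $i$ does not depend on $Q$, the same is true of $G$.

A finitely generated pro-$p$ group in which two consecutive terms of the
Zassenhaus filtration agree has finite rank, and so is a $p$-adic Lie group.
This is a theorem of Lazard (see \cite[Thm.\ 11.4 and Ch.\ 8]{DDMS}). By
Wintenberger's theorem (\cite{W1}, see also \cite[\S1.2]{W2}), a totally ramified
Galois extension of $K$ whose group is a $p$-adic Lie group is arithmetically
profinite, that is, all the $G^v$ are open in $G$. Since $G^v=1$ for $v>1+\eps$,
the group $G$ is finite.

If $K$ is ramified over $\QQ_p$, its ring of integers modulo the square of the
maximal ideal is $\FF_q[\pi]/(\pi^2)$. By Deligne's theorem on close local
fields (\cite{De}), the absolute Galois groups of $K$ and $\FF_q((1/t))$, taken
modulo their ramification groups of upper index $2$, are then isomorphic as
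filtered groups. As $1+\eps_q<2$, the result carries over.
\end{proof}

The theorem also gives the smallest different. For an infinite extension we
define the valuation of the different as the supremum over the finite Galois
subextensions, a uniformizer of $K$ having valuation $1$.

\begin{corollary}
For $K$ as in the theorem, the least valuation of the different of an infinite
totally ramified Galois pro-$p$ extension is $2+\eps_q$.
\end{corollary}
\begin{proof}
In the upper numbering, Hilbert's formula for this valuation is
\begin{equation}\label{different}
\int_{-1}^\infty\bigl(1-|G^v|^{-1}\bigr)\,dv.
\end{equation}
For $v<1+\eps_q$ the group $G/G^v$ is finite by the theorem, so $G^v$ is infinite
and the integrand is $1$. For an extension of depth $1+\eps_q$ the integrand
vanishes for $v>1+\eps_q$.
\end{proof}

\subsection{The affine line}

Let $P_q(u)$ be the Galois group of the maximal split $p$-extension of depth at
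most $u$. Recall that Ihara's constant $A(q)$ is the upper limit, as the genus
$g$ of a curve over $\FF_q$ tends to infinity, of its number of rational points
divided by $g$. By \cite{DV} we have $A(q)\le\sqrt q-1$.

\begin{lemma}\label{Ihara}
If $P_q(u)$ is infinite, then $u>1$ and $A(q)\ge2/(u-1)$.
\end{lemma}
\begin{proof}
A quotient of order $d$ gives a geometrically irreducible curve with at least $d$
rational points. By (\ref{different}) and the Hurwitz formula its genus satisfies
$2g-2\le(u-1)d$. By the Weil bound $g$ tends to infinity with $d$.
\end{proof}

\begin{theorem}\label{global}
Assume that $n$ is even or that $p\ge7$. Then $P_q(u)$ is infinite if and only
if $u\ge1+\eps_q$.
\end{theorem}
\begin{proof}
The condition is sufficient by Proposition \ref{tower}. For $p\ge7$ it is
necessary by Lemma \ref{totally ramified} and Theorem \ref{local}. For even $n$
and any $p$, Lemma \ref{Ihara} gives $2/(u-1)\le\sqrt q-1$, which says that
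$u\ge1+\eps_q$.
\end{proof}

For odd $n$, Proposition \ref{tower} and Lemma \ref{Ihara} have the following
immediate consequence.

\begin{corollary}
If $p\ge5$ and $q=p^{2h+1}$ with $h\ge1$, then
\[
A(q)\ge\frac{2}{\eps_q}=\frac{2(q-1)}{p^{h+1}+3+p^{-h}+q^{-1}}.
\]
\end{corollary}

\begin{example}
The bound of \cite{BBGS} is $2(p^h-1)(p^{h+1}-1)/(p^h+p^{h+1}-2)$, which for
$h=1$ is that of \cite{Zi}. Here are the first cases, with decimals truncated.
\[
\begin{array}{r|cccc}
q&1+\eps_q&\text{\cite{Zi,BBGS}}&2/\eps_q&\sqrt q-1\\ \hline
125&1.2274&6.85&8.79&10.18\\
343&1.1524&10.66&13.11&17.52\\
1331&1.0933&18.46&21.43&35.48
\end{array}
\]
For $q=125$ we have proved only that $1+\eps_q$ is an upper bound for the minimal
depth.
\end{example}

\end{document}
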